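\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{Boundary Data Attained by Stress-Free Martensite}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The theory of J.~M.~Ball and R.~D.~James explains martensitic microstructure by the failure of the elastic energy to attain its minimum, and Ball has asked for which boundary conditions the minimum is in fact attained. We consider the geometrically nonlinear problem in three dimensions, for every type of transformation from a cubic phase. For almost all lattice parameters we prove attainment for all linear data in the relative interior of the rank-one convex hull of the wells, although no formula for this hull is available. Moreover, every laminate with such a barycentre is generated by exactly stress-free deformations.
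\end{abstract}

\section{Introduction}

A crystal which has passed from a cubic phase into martensite is described in nonlinear elasticity by an energy $\int_\Omega W(\nabla u)\,dx$. Here $\Omega\subset\R^3$ is bounded and open, and $W\geq0$ vanishes exactly on the union of wells
\begin{equation}\label{wells}
K_C=\bigcup_{Q\in G}SO(3)\,Q^TC^{1/2}Q,
\end{equation}
where $G$ is the group of signed permutation matrices. The symmetric positive definite matrix $C$ is the square of the transformation stretch and is determined by the lattice parameters. After multiplying $u$ by a constant we may assume that $\det C=1$, so that $K_C$ lies in $\Sigma:=\{F\in\R^{3\times3}:\det F=1\}$. We call a matrix $F$ \emph{attained} if some Lipschitz map $u$ satisfies
\begin{equation}\label{problem}
\nabla u\in K_C\ \text{ a.e.~in }\Omega,\qquad u(x)=Fx\ \text{ on }\partial\Omega.
\end{equation}
Such a map is an exactly stress-free minimiser of the energy.

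Ball and James \cite{bj1,bj2} attributed the fine twinning of these materials to the absence of minimisers: the energy tends to zero only along increasingly oscillatory sequences, and one observes their Young measure. M\"uller and \v{S}ver\'ak \cite{ms96,ms99} then discovered by convex integration that, for two compatible wells in the plane, the minimum is attained throughout the relative interior of the set of data with zero relaxed energy. See \cite{dm,kirchheim} for the Baire category approach and \cite{kirchheim,rzz} for geometrically linear models. Problem 17 in Ball's list \cite{ball} asks to decide, for the energies of elastic crystals, which boundary conditions lead to attainment.

The results just quoted use an explicit description of the relaxed set. In three dimensions none is available, even for the three wells of the cubic-to-tetragonal transformation. Bhattacharya \cite{bhatta} showed that this set contains the identity, and Dolzmann and Kirchheim \cite{dk} that it contains a neighbourhood of the identity in $\Sigma$; further bounds are in \cite{peigney,bg}. The work closest to ours is that of Conti, Dolzmann and Kirchheim \cite{cdk}, who proved for the cubic-to-tetragonal transformation that all $F\in\Sigma$ near the identity are attained. We know of no attainment theorem for the wells \eqref{wells} which reaches up to the boundary of the hull.

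We work with the rank-one convex hull $K_C^{rc}\subset\Sigma$. It consists of the data that can be accommodated at zero energy by laminates, of any finite or infinite order. The matrices $C$ are grouped according to their symmetry into tetragonal, trigonal, orthorhombic, monoclinic and triclinic families, of dimension $1,1,2,3$ and $5$. With the definitions of Section \ref{prelim}, we have:

\begin{thm}\label{main}
Each of these families $\cF$ contains a meagre Lebesgue null set $\mathcal E$, which is countable in the tetragonal and trigonal cases, such that the following holds for all $C\in\cF\setminus\mathcal E$. The interior of $K_C^{rc}$ relative to $\Sigma$ is dense and of full measure in $K_C^{rc}$. For every $F$ in this interior and every nonempty bounded open $\Omega$, problem \eqref{problem} has infinitely many Lipschitz solutions.
\end{thm}

Thus, within the hull, non-attainment is confined to the relative boundary. There it does occur, for instance for the average of a simple tetragonal twin (see the end of Section \ref{conclusion}). The exact solutions can also reproduce the statistics of any laminated microstructure:

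\begin{thm}\label{young}
Let $C\in\cF\setminus\mathcal E$, and let $v$ be piecewise affine with $\nabla v$ a.e.~in the relative interior of $K_C^{rc}$. Let $(\nu_x)_{x\in\Omega}$ be a weakly* measurable family of laminates supported in $K_C$ with barycentres $\nabla v(x)$. Then there are Lipschitz maps $u_j$ with
\[
\nabla u_j\in K_C\ \text{ a.e.},\qquad u_j=v\ \text{ on }\partial\Omega,\qquad u_j\to v\ \text{ uniformly},
\]
whose gradients generate the Young measure $(\nu_x)$.
\end{thm}

One part of the argument needs no exceptional set. It extends the conclusion of \cite{cdk} for linear data to all transformations from a cubic phase.

\begin{cor}\label{all}
For every $C\neq I$ the attained matrices include a relatively open subset of $\Sigma$ which contains $SO(3)$ and has $K_C$ in its closure.
\end{cor}

These results do not answer Ball's question in full. We do not know whether $\mathcal E$ contains anything besides $I$, and the proof does not identify a particular $C$ outside $\mathcal E$. We do not classify the boundary points of $K_C^{rc}$. Nor do we treat points of the quasiconvex hull which lie outside $K^{rc}_C$, should there be any; frame indifference alone does not make the two notions of convexity agree \cite{cdd}.

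The idea of the proof is to vary the lattice parameters instead of computing the hull. By repeated twinning we find matrices $C'$ arbitrarily close to $C$ whose wells lie in the interior of $K_C^{rc}$, and convex integration shows that all of $K_{C'}^{rc}$ is then attained for $K_C$. These smaller hulls exhaust the interior of $K_C^{rc}$ unless the hull jumps at $C$, and jumps are rare.

Several ingredients come from elsewhere. Repeated twinning goes back to \cite{bhatta,dk}, and we obtain interior points from it as in the accessibility theorems of control theory \cite{krener}. The choice of a good parameter resembles Struwe's monotonicity trick \cite{struwe}. The piecewise affine constructions in $\Sigma$ are those of \cite{ms99}. To pass from approximate to exact solutions without changing the Young measure, we use the technique of Sz\'ekelyhidi and Wiedemann \cite[Section 3.1]{sw}, in which matching quadratic energies turn weak closeness into strong closeness.

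Section \ref{prelim} collects what we need about laminates, wells and twins, and Section \ref{proofs} contains the proofs. We construct exact solutions in Section \ref{exact}, vary the lattice parameters in Section \ref{vary}, carry out the twinning construction in Section \ref{twinning}, and assemble the results in Section \ref{conclusion}.

\section{Preliminaries}\label{prelim}

\subsection{Basic Notation}

We write $|F|^2=\tr(F^TF)$ and $(a\otimes b)x=(b\cdot x)a$. For subsets of $\Sigma$, topological notions are relative to $\Sigma$, and $|\cdot|$ is Haar measure. The five-dimensional manifold of symmetric positive definite matrices with determinant one is denoted by $\cP$.

For compactly supported probability measures on $\R^{3\times3}$ we use the Kantorovich distance $d(\mu,\nu)=\sup\{\int g\,d(\mu-\nu):\operatorname{Lip}g\leq1\}$. It is a separable metric, and it induces weak* convergence on measures supported in a fixed bounded set. The barycentre of $\nu$ is $\bar\nu$. If $u$ is Lipschitz on $\omega$, then $\mu_u$ is the image under $\nabla u$ of normalised Lebesgue measure on $\omega$. A bounded sequence $(\nabla u_j)$ \emph{generates} $(\nu_x)$ if
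\[
\int_\Omega g(x,\nabla u_j)\,dx\to\int_\Omega\int g(x,F)\,d\nu_x(F)\,dx
\]
for all continuous, or equivalently all Lipschitz, $g$ on $\overline\Omega\times\R^{3\times3}$.

A Lipschitz map is \emph{piecewise affine} if it is affine on each of countably many disjoint open sets which cover its domain up to a null set. We often modify a map on countably many disjoint open sets, keeping its values on their boundaries and a uniform bound on the gradient. The result is again Lipschitz and has the same boundary values.

\subsection{Laminates}

We refer to \cite{ms99,kirchheim} for the following standard notions. A function $f:\R^{3\times3}\to\R$ is \emph{rank-one convex} if it is convex along all lines of rank-one direction; it is then continuous. A compactly supported probability measure $\nu$ is a \emph{laminate} if $f(\bar\nu)\leq\int f\,d\nu$ for all such $f$. For compact $E$,
\[
E^{rc}=\{F:\ f(F)\leq\max_Ef\text{ for all rank-one convex }f\}
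\]
is compact and equals the set of barycentres of laminates supported in $E$. We have $(E^{rc})^{rc}=E^{rc}$ and, for invertible matrices $A,B$,
\begin{equation}\label{invariance}
(AEB)^{rc}=AE^{rc}B.
\end{equation}
Since $\pm\det$ are rank-one convex, $E\subset\Sigma$ implies $E^{rc}\subset\Sigma$.

The \emph{laminates of finite order in} $O\subset\Sigma$ are defined recursively. Dirac masses at points of $O$ belong to this class. So does $\theta\nu_1+(1-\theta)\nu_2$, $0<\theta<1$, whenever $\nu_1,\nu_2$ belong to it, $\operatorname{rank}(\bar\nu_1-\bar\nu_2)\leq1$ and $[\bar\nu_1,\bar\nu_2]\subset O$. We use two results from \cite[Sections 3 and 6]{ms99}.

\begin{thm}[M\"uller--\v{S}ver\'ak]\label{MS}
\begin{enumerate}
\item[a)] Let $E\subset\Sigma$ be compact, and let $O\subset\Sigma$ be open and bounded with $E^{rc}\subset O$. Every laminate supported in $E$ is a weak* limit of laminates of finite order in $O$ with the same barycentre.
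\item[b)] Let $B_1,B_2\in\Sigma$ with $\operatorname{rank}(B_1-B_2)=1$, let $F=\theta B_1+(1-\theta)B_2$ with $0<\theta<1$, and let $\delta>0$. On the unit cube there is a piecewise affine map $u$ with boundary values $Fx$ such that $\nabla u\in\Sigma$ and $\dist(\nabla u,[B_1,B_2])<\delta$ a.e., and $\dist(\nabla u,\{B_1,B_2\})\leq\delta$ outside a set of measure $\delta$.
\end{enumerate}
\end{thm}

In b) the mean of $\nabla u$ is $F$, so $\mu_u\to\theta\delta_{B_1}+(1-\theta)\delta_{B_2}$ as $\delta\to0$. The two parts combine in the usual way.

\begin{lem}\label{realise}
Let $E$ and $O$ be as in Theorem \ref{MS}a), and let $\nu$ be a laminate supported in $E$. For every bounded open $\omega$ and $\epsilon>0$ there is a piecewise affine map $u$ with $u=\bar\nu x$ on $\partial\omega$ and
\[
\nabla u\in O\ \text{ a.e.},\qquad\|u-\bar\nu x\|_\infty<\epsilon,\qquad d(\mu_u,\nu)<\epsilon.
\]
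\end{lem}

\begin{proof}
We can fill $\omega$ up to a null set with small cubes carrying rescaled copies of one map. It therefore suffices to treat the unit cube and to ignore the uniform estimate. By Theorem \ref{MS}a) we may assume that $\nu$ is of finite order in $O$. We argue by induction, showing in addition that $\nabla u$ stays in a compact subset of $O$.

Dirac masses are trivial. Let $\nu=\theta\nu_1+(1-\theta)\nu_2$ and $B_i=\bar\nu_i$, and let $u_i$ be maps for $\nu_i$ with accuracy $\epsilon/2$. If $B_1=B_2$, use copies of $u_1$ and $u_2$ in the proportions $\theta$ and $1-\theta$. Otherwise take $u$ from Theorem \ref{MS}b). On an affine piece with $|\nabla u-B_i|\leq\delta$ we have $\nabla u=PB_i$, where $P\in\Sigma$ and $|P-I|=O(\delta)$. Fill this piece with cubes, and replace $u$ on each by a rescaled and translated copy of $Pu_i$. For small $\delta$ the new gradient lies in a compact subset of $O$, and its distribution is within $\epsilon$ of $\nu$.
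\end{proof}

We shall also need local coordinates on $\Sigma$ whose coordinate lines have rank one.

\begin{lem}\label{box}
For $F\in\Sigma$ there is a smooth map $\Xi:\R^8\to\Sigma$ with $\Xi(0)=F$ which is a diffeomorphism near $0$ and has the following property. If $\beta_1,\dots,\beta_8$ are finitely supported probability measures on $\R$ with mean zero, then the image of $\beta_1\otimes\dots\otimes\beta_8$ under $\Xi$ is a laminate with barycentre $F$.
\end{lem}

\begin{proof}
The rank-one matrices $e_i\otimes e_j$ ($i\neq j$) and $(e_i+e_3)\otimes(e_i-e_3)$ ($i=1,2$) form a basis $N_1,\dots,N_8$ of the trace-free matrices. Set
\[
\Xi(s)=F(I+s_1N_1)\cdots(I+s_8N_8).
\]
Every factor lies in $\Sigma$, and $D\Xi(0)$ is bijective onto the tangent space of $\Sigma$. The map $\Xi$ is affine in each variable, with partial derivatives of rank one. Hence $f\circ\Xi$ is separately convex for rank-one convex $f$, and we apply Jensen's inequality in one variable after another.
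\end{proof}

\subsection{Wells and Their Hulls}

Let $\cN$ consist of the nine unit vectors $e_i$ and $(e_i\pm e_j)/\sqrt2$, $i<j$. For $n\in\cN$ the reflection $R_n=I-2n\otimes n$ belongs to $G$. A \emph{family} is a set
\[
\cF_S=\{C\in\cP:\ C\text{ commutes with }R_n\text{ for all }n\in S\},\qquad S\subset\cN.
\]
The matrix logarithm identifies $\cF_S$ with a vector space, and this defines its analytic structure and its Lebesgue measure. If the vectors in $S$ are pairwise orthogonal, the family is \emph{triclinic} ($S=\emptyset$), \emph{monoclinic} (one vector) or \emph{orthorhombic} (two or three vectors). Otherwise two elements of $S$ are eigenvectors for the same eigenvalue. Then $\cF_S$ is either $\{I\}$ or a curve
\begin{equation}\label{curve}
C(\eta)=\eta^2a\otimes a+\eta^{-1}(I-a\otimes a),\qquad\eta>0.
\end{equation}
The unit vector $a$ is parallel to an edge of the cube (\emph{tetragonal}) or to a main diagonal (\emph{trigonal}). This is the usual list of transformations \cite{bhattabook}.

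Write $H_C=K_C^{rc}$, and let $\cL_C$ be the set of laminates supported in $K_C$.

\begin{defn}
The \emph{stable hull} $V_C$ is the set of those $F\in\Sigma$ for which $\tilde F\in H_{\tilde C}$ holds for all $(\tilde F,\tilde C)$ in a neighbourhood of $(F,C)$ in $\Sigma\times\cP$. We write $C'\preceq C$ if $K_{C'}\subset H_C$, and $C'\prec C$ if $K_{C'}\subset V_C$.
\end{defn}

Clearly $V_C$ is an open subset of $H_C$, and $\preceq$ is reflexive and transitive. The set $K_{C'}$ is a single orbit of the action $F\mapsto RFQ$, where $R\in SO(3)$ and $Q\in G\cap SO(3)$. By \eqref{invariance} this action preserves $H_C$, hence also $V_C$. So it suffices to check either inclusion for one element of $K_{C'}$. By polar decomposition, $\prec$ is the interior of the relation $\preceq$ in $\cP\times\cP$.

\begin{lem}\label{order}
\begin{enumerate}
\item[a)] If $C_k\to C$ and $\nu_k\in\cL_{C_k}$, then a subsequence of $(\nu_k)$ converges to an element of $\cL_C$. In particular the relation $F\in H_C$ is closed.
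\item[b)] If $E\subset V_C$ is compact, then $E^{rc}\subset V_C$. In particular $C'\prec C$ implies $H_{C'}\subset V_C$, and $C''\preceq C'\prec C$ implies $C''\prec C$.
\item[c)] We have $|F|^2=\tr C$ on $K_C$, $|F|^2\leq\tr C$ on $H_C$, and $|F|^2<\tr C$ on $\inte H_C$.
\end{enumerate}
\end{lem}

\begin{proof}
a) The supports are uniformly bounded, and Jensen's inequality passes to the limit.

b) By compactness, $AE\subset H_{\tilde C}$ for all $(A,\tilde C)$ in a neighbourhood of $(I,C)$ in $\Sigma\times\cP$. By \eqref{invariance}, $AE^{rc}\subset H_{\tilde C}$ for the same pairs. For $F\in E^{rc}$ the matrices $AF$ fill a neighbourhood of $F$, so $F\in V_C$.

c) The first claim is clear, and the others follow from the strict convexity of $|F|^2$. For the last one, note that an interior point is the midpoint of a nontrivial segment in $H_C$.
\end{proof}

\subsection{Twins}

For $n\in\cN$, $C\in\cP$ and $t\in\R$ we define
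\[
\gamma=n-\frac{C^{-1}n}{n\cdot C^{-1}n},\qquad L_t=I-t\,\gamma\otimes n,\qquad T_{n,t}C=L_t^TCL_t.
\]
Since $\gamma\cdot n=0$, we have $\det L_t=1$ and $L_sL_t=L_{s+t}$. The map $(t,C)\mapsto T_{n,t}C\in\cP$ is real analytic, and $T_{n,0}$ is the identity. Moreover $\gamma=0$ exactly when $C$ commutes with $R_n$. The next lemma is Mallard's law \cite{bhattabook} in the form that we need.

\begin{lem}\label{twin}
The matrices $C$ and $T_{n,t}C$ define the same quadratic form on $n^\perp$. The matrix $T_{n,1}C$ commutes with $R_n$, and $T_{n,2}C=R_nCR_n$. For $0\leq t\leq2$ we have $T_{n,t}C\preceq C$.
\end{lem}

\begin{proof}
The first claim holds because $L_t$ is the identity on $n^\perp$. Put $C_0=T_{n,1}C$. The vector $CL_1n$ is parallel to $n$, so $w\cdot C_0n=w\cdot CL_1n=0$ for $w\perp n$. Thus $C_0$ commutes with $R_n$. From $C=L_{-1}^TC_0L_{-1}$ and $R_nL_{-1}R_n=L_1$ we get
\[
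R_nCR_n=L_1^TC_0L_1=T_{n,2}C.
\]
Hence $C^{1/2}L_t$, $0\leq t\leq2$, is a segment of rank at most one whose endpoints lie in $K_C$. It is therefore contained in $H_C$.
\end{proof}

\begin{lem}\label{symmetrise}
Let $C\in\cF_S$ and $C'\in\cP$. There is $C''\in\cF_S$ with $C''\preceq C'$ and $\tr(C^{-1}C'')\leq\tr(C^{-1}C')$. If $C'\to C$, then $C''\to C$.
\end{lem}

\begin{proof}
Let $C''$ minimise $\varphi(D)=\tr(C^{-1}D)$ on the compact set $\{D\preceq C'\}$. Suppose that $C''$ does not commute with $R_n$ for some $n\in S$, and form $\gamma\neq0$ and $L_t$ from $C''$. Then
\[
t\mapsto\varphi(T_{n,t}C'')=|(C'')^{1/2}L_tC^{-1/2}|^2
\]
is strictly convex. It takes the same value at $t=0$ and $t=2$, because $C$ commutes with $R_n$. Its value at $t=1$ is therefore smaller, which contradicts minimality by Lemma \ref{twin}. So $C''\in\cF_S$.

If $C'\to C$, the eigenvalues of $C^{-1/2}C''C^{-1/2}$ are positive, their product is $1$, and their sum tends to $3$. Hence they all tend to $1$.
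\end{proof}

\section{Proof of Theorems \ref{main} and \ref{young}}\label{proofs}

Given a word $(n_1,\dots,n_N)$ in $\cN$, consider the real analytic map
\[
\Phi:\R^N\times\cP\to\cP,\qquad\Phi(t,C)=T_{n_N,t_N}\cdots T_{n_1,t_1}C.
\]
Let $J(t,C)$ be the sum of the squares of the $5\times5$ minors of $D_t\Phi(t,C)$, where $\Phi$ is regarded as a map into $\R^9$. Then $J$ is real analytic, and it is nonzero exactly where $\Phi(\cdot,C)$ is a submersion into $\cP$. The geometric input to both theorems is the following statement, which we prove in Section \ref{twinning}.

\begin{prop}\label{access}
\begin{enumerate}
\item[a)] If $t\in(0,2)^N$ and $J(t,C)\neq0$, then $\Phi(t,C)\prec C$.
\item[b)] For every $C\neq I$ there are a word and a sequence $t^k\in(0,2)^N$ with $t^k\to0$ and $J(t^k,C)\neq0$ for all $k$.
\end{enumerate}
In particular, every $C\neq I$ is the limit of a sequence $C_k\prec C$.
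\end{prop}

\subsection{From the Stable Hull to Exact Solutions}\label{exact}

\begin{prop}\label{solutions}
Let $C\neq I$, let $v$ be piecewise affine on $\Omega$ with $\nabla v\in V_C$ a.e., and let $\epsilon>0$. There is a Lipschitz map $u$ with $\nabla u\in K_C$ a.e., $u=v$ on $\partial\Omega$, $\|u-v\|_\infty\leq\epsilon$ and
\begin{equation}\label{strong}
\int_\Omega|\nabla u-\nabla v|^2\,dx\leq\int_\Omega\left(\tr C-|\nabla v|^2\right)dx+\epsilon.
\end{equation}
\end{prop}

\begin{proof}
Let $X$ be the set of piecewise affine maps $w$ with $w=v$ on $\partial\Omega$ and $\nabla w\in V_C$ a.e. These maps are uniformly Lipschitz, so uniform convergence of a sequence in $X$ implies weak convergence of the gradients in $L^2$.

We claim that every $w\in X$ is the uniform limit of maps $w_l\in X$ with $\int_\Omega\dist(\nabla w_l,K_C)\,dx\to0$. Take $C_k\prec C$ with $C_k\to C$ from Proposition \ref{access}, and consider an affine piece of $w$, with gradient $F\in V_C$. By the definition of $V_C$ we have $F\in H_{C_k}$ for all large $k$. Choose such a $k$ for which $K_{C_k}$ is within distance $1/l$ of $K_C$. Then $F$ is the barycentre of a laminate supported in $K_{C_k}$, and $K_{C_k}^{rc}\subset V_C$ by Lemma \ref{order}b). On this piece we apply Lemma \ref{realise} with $O=V_C$ and accuracy $1/l$. Doing so on all pieces defines $w_l$ and proves the claim.

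Starting from $u_0=v$, we can therefore choose $u_{j+1}\in X$ inductively such that
\begin{gather*}
\|u_{j+1}-u_j\|_\infty\leq2^{-j-1}\epsilon,\qquad\int_\Omega\dist(\nabla u_{j+1},K_C)\,dx\leq2^{-j},\\
\left|\int_\Omega\nabla u_i:(\nabla u_{j+1}-\nabla u_j)\,dx\right|\leq2^{-j-2}\epsilon\quad\text{for }0\leq i\leq j.
\end{gather*}
Let $u$ be the uniform limit. Lemma \ref{order}c) and weak lower semicontinuity give $\int_\Omega|\nabla u|^2\leq|\Omega|\tr C$. Summing the last estimate over $j\geq i$, we obtain
\begin{align*}
\int_\Omega|\nabla u-\nabla u_i|^2&=\int_\Omega\left(|\nabla u|^2-|\nabla u_i|^2\right)-2\int_\Omega\nabla u_i:(\nabla u-\nabla u_i)\\
&\leq\int_\Omega\left(\tr C-|\nabla u_i|^2\right)+2^{-i}\epsilon.
\end{align*}
The case $i=0$ is \eqref{strong}. Since $|F|^2=\tr C$ on $K_C$, the right hand side tends to zero as $i\to\infty$. Thus $\nabla u_i\to\nabla u$ in $L^2$, and $\nabla u\in K_C$ a.e.
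\end{proof}

\subsection{Variation of the Lattice Parameters}\label{vary}

It remains to compare $V_C$ with $H_C$.

\begin{defn}
We call $C\in\cP$ \emph{regular} if there is a sequence $C_k\prec C$ with $C_k\to C$ and $|H_{C_k}|\to|H_C|$, such that every $\nu\in\cL_C$ is the limit of a sequence $\nu_k\in\cL_{C_k}$.
\end{defn}

\begin{prop}\label{regular}
Let $C$ be regular.
\begin{enumerate}
\item[a)] We have $V_C=\inte H_C$, and this set is dense and of full measure in $H_C$.
\item[b)] Every $\nu\in\cL_C$ with $\bar\nu\in V_C$ is a limit of laminates with barycentre $\bar\nu$ and compact support in $V_C$.
\end{enumerate}
\end{prop}

\begin{proof}
a) By Lemma \ref{order}b), $H_{C_k}\subset V_C\subset H_C$. Hence $|H_C\setminus V_C|=0$. Each point of $H_C$ is the barycentre of some $\nu\in\cL_C$, and so is the limit of the points $\bar\nu_k\in V_C$.

Let $F\in\inte H_C$. Take $\Xi$ from Lemma \ref{box}, and $r>0$ so small that $\Xi$ maps $(-r,r)^8$ diffeomorphically into $H_C$. Then $\Xi(s)\in V_C$ for a.e.~$s\in(-r,r)^8$. By Fubini's theorem we can choose $s_i^-\in(-r,0)$ and $s_i^+\in(0,r)$ such that all $2^8$ points $\Xi(s_1^\pm,\dots,s_8^\pm)$ lie in $V_C$. By Lemma \ref{box}, $F$ is in the rank-one convex hull of these points. Lemma \ref{order}b) gives $F\in V_C$.

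b) Put $F=\bar\nu$, and take $\Xi$ for this $F$ and $r>0$ with $\Xi([-r,r]^8)\subset V_C$. Let $\nu_k\in\cL_{C_k}$ converge to $\nu$. For large $k$ we can write $\bar\nu_k=\Xi(s^k)$ with $s^k\to0$. Let $\beta_i^k$ be the probability measure with mean zero on the two points $s_i^k$ and $-r\operatorname{sgn}s_i^k$; it is $\delta_0$ if $s_i^k=0$. Lemma \ref{box} yields a laminate $\beta^k$ with barycentre $F$ and finite support in $V_C$, which gives the point $\bar\nu_k$ a mass of at least
\[
m_k=\prod_{i=1}^8\frac{r}{r+|s_i^k|}\longrightarrow1.
\]
The probability measure $\beta^k+m_k(\nu_k-\delta_{\bar\nu_k})$ is again a laminate with barycentre $F$, by Jensen's inequality for $\nu_k$ and $\beta^k$. It has compact support in the bounded set $V_C$, and it converges to $\nu$.
\end{proof}

\begin{prop}\label{generic}
In a family $\cF=\cF_S\neq\{I\}$, the matrices which are not regular form a meagre Lebesgue null set. If $\cF$ is a curve, this set is countable.
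\end{prop}

\begin{proof}
\textbf{Step 1. Semicontinuity.} Fix a $d$-dense sequence $(\mu_j)$ of compactly supported probability measures, and define $\Psi:\cF\to\R^{\mathbb N}$ by
\[
\Psi(C)=\bigl(|H_C|,\ d(\mu_1,\cL_C),\ d(\mu_2,\cL_C),\dots\bigr).
\]
We give $\R^{\mathbb N}$ a metric inducing the product topology. By Lemma \ref{order}a) and Fatou's lemma, the first component is upper semicontinuous. By the same part of Lemma \ref{order}, the others are lower semicontinuous. So $\Psi$ is Borel, and it is continuous at all points outside a meagre set. Observe that $C$ is regular as soon as there are $C_k\in\cF$ with
\begin{equation}\label{criterion}
C_k\prec C,\qquad C_k\to C,\qquad\Psi(C_k)\to\Psi(C).
\end{equation}
Indeed, for $\nu\in\cL_C$ the triangle inequality then gives $\limsup_kd(\nu,\cL_{C_k})\leq2d(\nu,\mu_j)$ for every $j$.

\medskip
\noindent\textbf{Step 2. Triclinic, monoclinic and orthorhombic families.} Suppose that the vectors in $S$ are pairwise orthogonal. Let $\Pi$ be the composition, in any order, of the maps $T_{n,1}$ with $n\in S$. If $n'\perp n$, then $R_{n'}n=n$, and so
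\[
T_{n,1}(R_{n'}CR_{n'})=R_{n'}(T_{n,1}C)R_{n'}.
\]
Thus $T_{n,1}$ preserves the property of commuting with $R_{n'}$. By Lemma \ref{twin}, $\Pi$ is an analytic map from $\cP$ to $\cF$ which is the identity on $\cF$ and satisfies $\Pi C\preceq C$.

Apply Proposition \ref{access}b) to one matrix in $\cF\setminus\{I\}$, and with the resulting word and sequence define
\[
\Theta_k:\cF\to\cF,\qquad\Theta_k(C)=\Pi\,\Phi(t^k,C).
\]
Since $t^k\to0$, these maps converge to the identity locally in $C^1$. Each $J(t^k,\cdot)$ is analytic and not identically zero on $\cF$, so its zero set is closed and null. The union $Z$ of these zero sets is null and meagre. By Proposition \ref{access}a) and Lemma \ref{order}b),
\[
\Theta_k(C)\prec C\qquad\text{for all }k\text{ and all }C\in\cF\setminus Z.
\]
Hence every continuity point of $\Psi$ outside $Z$ satisfies \eqref{criterion}, and the irregular matrices form a meagre set.

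Next, let $B$ be a closed ball in $\cF$, in logarithmic coordinates, and let $\epsilon>0$. By Lusin's theorem, $\Psi$ is uniformly continuous on a compact set $Y\subset2B$ with $|2B\setminus Y|<\epsilon$. For large $k$ the map $\Theta_k$ sends $B$ injectively into $2B$ with Jacobian at least $1/2$. So both $C$ and $\Theta_k(C)$ lie in $Y$, except for $C$ in a subset of $B$ of measure $3\epsilon$. It follows that $\Psi\circ\Theta_k\to\Psi$ in measure on $B$, and therefore a.e.~along a subsequence. Thus \eqref{criterion} holds for a.e.~$C\in\cF$.

\medskip
\noindent\textbf{Step 3. Monotonicity along the curves.} Now let $\cF$ be the curve \eqref{curve}. We treat $\eta>1$; for $\eta<1$ all inequalities between parameters are reversed. We claim that
\begin{equation}\label{monotone}
C(\eta')\prec C(\eta)\qquad\text{for }1\leq\eta'<\eta.
\end{equation}
Proposition \ref{access} provides $C_k\prec C(\eta)$ converging to $C(\eta)$. Lemmas \ref{symmetrise} and \ref{order}b) then give $\eta_k\to\eta$ with $C(\eta_k)\prec C(\eta)$. By Lemma \ref{order}c), $\tr C(\eta_k)<\tr C(\eta)$. As $\tr C(\eta)=\eta^2+2/\eta$ is increasing for $\eta>1$, we have $\eta_k<\eta$ for large $k$.

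The set $\{s\in[\eta',\eta]:C(s)\preceq C(\eta)\}$ is nonempty and, by Lemma \ref{order}a), closed. If its minimum exceeded $\eta'$, the previous paragraph applied at this minimum would produce a smaller element. Hence $C(\eta')\preceq C(\eta)$ whenever $1\leq\eta'<\eta$. Choosing $k$ with $\eta'<\eta_k<\eta$, we find $C(\eta')\preceq C(\eta_k)\prec C(\eta)$, and \eqref{monotone} follows.

\medskip
\noindent\textbf{Step 4. Countability.} We use an old argument of W.~H.~Young on cluster values. Suppose that $\eta>1$ and $C(\eta)$ is not regular. By \eqref{criterion} and \eqref{monotone}, there is no sequence $\eta_k<\eta$ with $\eta_k\to\eta$ and $\Psi(C(\eta_k))\to\Psi(C(\eta))$. So there are a rational $q\in(1,\eta)$ and a member $U$ of a fixed countable base of $\R^{\mathbb N}$ such that
\[
\eta=\min\{s>q:\ \Psi(C(s))\in U\}.
\]
The pair $(q,U)$ determines $\eta$, and there are only countably many such pairs.
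\end{proof}

\subsection{Iterated Twinning}\label{twinning}

\begin{proof}[Proof of Proposition \ref{access}]
a) The map $(t',\tilde C)\mapsto(\Phi(t',\tilde C),\tilde C)$ is a submersion at $(t,C)$. The image of $(0,2)^N\times\cP$ is therefore a neighbourhood of $(\Phi(t,C),C)$. By Lemma \ref{twin} and transitivity, this image is contained in the relation $\preceq$. Hence $\Phi(t,C)\prec C$.

b) Call $C$ \emph{nondegenerate} if $J(t,C)\neq0$ for some word and some $t\in\R^N$. The analytic function $J(\cdot,C)$ is then nonzero on a dense subset of $\R^N$, which provides the sequence $t^k$. So we must show that every $C\neq I$ is nondegenerate. Note that if $T_{n,s}C$ is nondegenerate for some $n$ and $s$, then so is $C$, because we can put $n$ at the beginning of the word.

\medskip
\noindent\textbf{Step 1. Diagonal matrices with distinct entries.} Let $C=\diag(c_1,c_2,c_3)$ and $n=(e_i\pm e_j)/\sqrt2$. With $\delta_{ij}=(c_i-c_j)/(c_i+c_j)$, the definition of $\gamma$ gives $C\gamma=\delta_{ij}(c_ie_i\mp c_je_j)/\sqrt2$. Therefore
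\begin{equation}\label{derivative}
\begin{aligned}
\frac{d}{dt}\Big|_{t=0}T_{n,t}C&=-C\gamma\otimes n-n\otimes C\gamma\\
&=-\delta_{ij}\Bigl(c_i\,e_i\otimes e_i-c_j\,e_j\otimes e_j\pm\frac{c_i-c_j}{2}(e_i\otimes e_j+e_j\otimes e_i)\Bigr).
\end{aligned}
\end{equation}
For the word made of these six normals, the matrices \eqref{derivative} are the partial derivatives of $\Phi(\cdot,C)$ at $t=0$. If the $c_i$ are distinct, their span contains the three symmetric off-diagonal directions and the matrices $c_i\,e_i\otimes e_i-c_j\,e_j\otimes e_j$. It thus has dimension five, and $C$ is nondegenerate.

\medskip
\noindent\textbf{Step 2. Diagonal matrices with a repeated entry.} Let $C\neq I$ be diagonal with two equal entries. After permuting the coordinates, $c_1\neq c_2=c_3$. Put $C'=T_{n,s}C$ with $n=(e_1+e_2)/\sqrt2$. Since $n$ and $\gamma$ are orthogonal to $e_3$, we have $C'e_3=c_3e_3$. By \eqref{derivative}, $C'_{11}=\lambda c_1$ with $\lambda=1-\delta_{12}s+O(s^2)$. Lemma \ref{twin} and the determinant constraint give
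\[
T_{e_2,1}C'=\diag(\lambda c_1,\ \lambda^{-1}c_2,\ c_3).
\]
For small $s\neq0$ these entries are distinct, so $C$ is nondegenerate by Step 1.

\medskip
\noindent\textbf{Step 3. General matrices.} If $C\neq I$, then $\tr C>3$, and after permuting the coordinates $C_{11}>1$. By Lemma \ref{twin}, $T_{e_3,1}$ annihilates the entries $(1,3)$ and $(2,3)$ and keeps the entry $(1,1)$. After that, $T_{e_2,1}$ annihilates the entries $(1,2)$ and $(2,3)$ and keeps the entries $(1,1)$ and $(1,3)$. So $T_{e_2,1}T_{e_3,1}C$ is diagonal with first entry $C_{11}\neq1$. It is nondegenerate by Steps 1 and 2, and hence so is $C$.

\medskip
The final assertion of the proposition follows with $C_k=\Phi(t^k,C)$.
\end{proof}

\subsection{Proof of the Theorems and of Corollary \ref{all}}\label{conclusion}

Let $\mathcal E$ be the set of matrices in $\cF$ which are not regular. It has the required size by Proposition \ref{generic}, and it contains $I$ because $V_I=\emptyset$.

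\subsubsection{Proof of Theorem \ref{main}}

Let $C\in\cF\setminus\mathcal E$. Proposition \ref{regular}a) gives the statements about $\inte H_C$ and shows that this set equals $V_C$. For $F\in\inte H_C$ we apply Proposition \ref{solutions} to $v(x)=Fx$. As $\epsilon\to0$ we obtain solutions of \eqref{problem} which converge uniformly to $v$. By Lemma \ref{order}c), $v$ is not itself a solution, so there are infinitely many of them.\qed

\subsubsection{Proof of Theorem \ref{young}}

Again $\inte H_C=V_C$. Given $j$, subdivide the affine pieces of $v$, up to a null set, into countably many open sets $\omega$ of diameter at most $1/j$. The average
\[
\nu_\omega=\frac1{|\omega|}\int_\omega\nu_x\,dx
\]
belongs to $\cL_C$, because the $\nu_x$ with $x\in\omega$ all have the same barycentre $\nabla v|_\omega\in V_C$. By Proposition \ref{regular}b), Lemma \ref{order}b) and Lemma \ref{realise}, we can modify $v$ in each $\omega$ to obtain a piecewise affine map $w_j$ with $w_j=v$ on $\partial\Omega$ and
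\[
\nabla w_j\in V_C\ \text{ a.e.},\qquad\|w_j-v\|_\infty\leq\frac1j,\qquad d(\mu_{w_j|_\omega},\nu_\omega)\leq\frac1j\ \text{ for all }\omega.
\]
If $g(x,F)$ is Lipschitz, then freezing $x$ in each $\omega$ shows that
\[
\left|\int_\Omega g(x,\nabla w_j)\,dx-\int_\Omega\int g(x,F)\,d\nu_x(F)\,dx\right|\leq\frac3j\,|\Omega|\operatorname{Lip}g.
\]
So $(\nabla w_j)$ generates $(\nu_x)$. In particular $\int_\Omega|\nabla w_j|^2\to|\Omega|\tr C$.

Let $u_j$ be the exact solution which Proposition \ref{solutions} assigns to $w_j$ and $\epsilon=1/j$. Then $u_j\to v$ uniformly, and \eqref{strong} gives $\nabla u_j-\nabla w_j\to0$ in $L^2$. Hence $(\nabla u_j)$ generates $(\nu_x)$ as well.\qed

\subsubsection{Proof of Corollary \ref{all}}

For every $C\neq I$, all matrices in the open set $V_C$ are attained, by Proposition \ref{solutions}. With $C_k$ from Proposition \ref{access} we have $K_{C_k}\subset V_C$, so $K_C\subset\overline{V_C}$. Lemma \ref{symmetrise} for the family $\cF_\cN=\{I\}$ gives $I\preceq C_1\prec C$. Hence $SO(3)=K_I\subset V_C$.\qed

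\medskip
We close with the classical reason (cf.~\cite{bj2}) why the interior cannot be replaced by the whole hull in Theorem \ref{main}. Let $C$ be diagonal with $C_{11}\neq C_{22}$, let $n=(e_1+e_2)/\sqrt2$, and let $F=C^{1/2}L_1\in H_C\setminus K_C$ be the midpoint of the corresponding twin. The vector $w=(1,-1,1)$ is orthogonal to $n$, so
\[
|Fw|^2=\tr C=|Aw|^2\qquad\text{for all }A\in K_C.
\]
For a solution of \eqref{problem}, the field $(\nabla u)w$ would have mean $Fw$ and constant length $|Fw|$, and would thus equal $Fw$ a.e. The boundary condition would then force $u=Fx$, which is not a solution.

\begin{thebibliography}{99}

\bibitem{ball} J.~M. Ball, Some open problems in elasticity. In \emph{Geometry, Mechanics, and Dynamics}, Springer, New York, 2002, 3--59.

\bibitem{bg} J.~M. Ball and M. Galanopoulou, Compatibility of martensitic microstructures in polycrystals. arXiv:2607.12572.

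\bibitem{bj1} J.~M. Ball and R.~D. James, Fine phase mixtures as minimizers of energy. \emph{Arch. Rational Mech. Anal.} 100 (1987), 13--52.

\bibitem{bj2} J.~M. Ball and R.~D. James, Proposed experimental tests of a theory of fine microstructure and the two-well problem. \emph{Phil. Trans. R. Soc. Lond. A} 338 (1992), 389--450.

\bibitem{bhatta} K. Bhattacharya, Self-accommodation in martensite. \emph{Arch. Rational Mech. Anal.} 120 (1992), 201--244.

\bibitem{bhattabook} K. Bhattacharya, \emph{Microstructure of Martensite}. Oxford University Press, 2003.

\bibitem{cdd} S. Conti, G. Dolzmann and P. Dondl, A frame-indifferent rank-one convex function in three dimensions which is not quasiconvex. arXiv:2610.31886.

\bibitem{cdk} S. Conti, G. Dolzmann and B. Kirchheim, Existence of Lipschitz minimizers for the three-well problem in solid-solid phase transitions. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 24 (2007), 953--962.

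\bibitem{dm} B. Dacorogna and P. Marcellini, \emph{Implicit Partial Differential Equations}. Birkh\"auser, Boston, 1999.

\bibitem{dk} G. Dolzmann and B. Kirchheim, Liquid-like behavior of shape memory alloys. \emph{C. R. Math. Acad. Sci. Paris} 336 (2003), 441--446.

\bibitem{kirchheim} B. Kirchheim, \emph{Rigidity and Geometry of Microstructures}. Lecture Note 16, Max Planck Institute for Mathematics in the Sciences, Leipzig, 2003.

\bibitem{krener} A.~J. Krener, A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems. \emph{SIAM J. Control} 12 (1974), 43--52.

\bibitem{ms96} S. M\"uller and V. \v{S}ver\'ak, Attainment results for the two-well problem by convex integration. In \emph{Geometric Analysis and the Calculus of Variations}, International Press, 1996, 239--251.

\bibitem{ms99} S. M\"uller and V. \v{S}ver\'ak, Convex integration with constraints and applications to phase transitions and partial differential equations. \emph{J. Eur. Math. Soc.} 1 (1999), 393--422.

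\bibitem{peigney} M. Peigney, On the energy-minimizing strains in martensitic microstructures. Part 1: Geometrically nonlinear theory. \emph{J. Mech. Phys. Solids} 61 (2013), 1489--1510.

\bibitem{rzz} A. R\"uland, C. Zillinger and B. Zwicknagl, Higher Sobolev regularity of convex integration solutions in elasticity: the Dirichlet problem with affine data in $\operatorname{int}(K^{lc})$. \emph{SIAM J. Math. Anal.} 50 (2018), 3791--3841.

\bibitem{struwe} M. Struwe, The existence of surfaces of constant mean curvature with free boundaries. \emph{Acta Math.} 160 (1988), 19--64.

\bibitem{sw} L. Sz\'ekelyhidi Jr. and E. Wiedemann, Young measures generated by ideal incompressible fluid flows. \emph{Arch. Ration. Mech. Anal.} 206 (2012), 333--366.

\end{thebibliography}

\end{document}
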